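\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Go}{\mathcal{G}^{(0)}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\EM}{\varnothing}
\DeclareMathOperator{\Sub}{Sub}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{ex}[theo]{Example}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\title{Simplicity of boundary quotients of right LCM semigroups without the Hausdorff condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize simplicity of the boundary quotient $\Q(P)$ of an arbitrary right LCM semigroup $P$, removing the Hausdorff hypothesis from a theorem of Starling. The main step is an algebraic criterion, in terms of locally finite subgroups of isotropy groups, for the singular ideal of a second countable \'etale groupoid to vanish. When the isotropy groups are amenable, we deduce that a nonzero singular ideal meets the convolution algebra. This answers a question of Clark, Exel, Pardo, Sims and Starling positively for amenable groupoids. We show that the answer is negative in general, even for the groupoid of a finitely generated right LCM semigroup.
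\end{abstract}

\tableofcontents

\section{Introduction}

A right LCM semigroup is a left cancellative monoid $P$ in which any two principal right ideals have empty or principal intersection. Brownlowe, Ramagge, Robertson and Whittaker \cite{BRRW14} attached to such a semigroup a boundary quotient $\Q(P)$, and the resulting class includes the Cuntz algebras and Nekrashevych's algebras of self-similar groups. Starling \cite{St15} identified $\Q(P)$ with the full C*-algebra of an ample groupoid $\G(P)$. He used this to determine when $\Q(P)$ is simple and purely infinite \cite[Theorems 4.12 and 4.15]{St15}, assuming a condition (H) which is equivalent to $\G(P)$ being Hausdorff. Our purpose is to remove (H).

The difficulty is the \emph{singular ideal} $J$ in the reduced C*-algebra of a non-Hausdorff groupoid. Simplicity modulo $J$ is well understood \cite{KM21,KKLRU21}, and the recent uniqueness theorem for boundary quotients in \cite{St26} is likewise a statement modulo $J$. It is also known when $J$ meets the convolution algebra \cite{SS21,BGHL25}. Clark, Exel, Pardo, Sims and Starling \cite{CEPSS19} asked whether a nonzero $J$ must meet it, at least for minimal effective ample groupoids. This is known for contracting self-similar groups \cite{GNSV25}, under a finiteness condition \cite{BGHL25}, and for isotropy groups which are direct limits of virtually torsion-free solvable groups \cite{Hu25}. On the other hand, the intersection need not be dense in $J$ \cite{MS25}. For torsion-free isotropy, vanishing of $J$ is characterized in \cite{NS23}. The closest work to ours is that of Hume \cite{Hu25}, who associates to each unit $x$ a family $\X(x)$ of subgroups of its isotropy group and shows that $J=0$ is equivalent to an analytic weak containment condition on these families.

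We replace weak containment by an algebraic condition. Theorem \ref{singular} states that $J=0$ if and only if each isotropy group has a locally finite subgroup $\Lambda$ whose group algebra acts faithfully on the coset spaces $\Lambda/X$, where $X$ runs over the members of $\X(x)$ contained in $\Lambda$. No amenability is assumed. When the isotropy groups are amenable, the same theorem answers the question of \cite{CEPSS19} positively. Example \ref{freeex} shows that the answer is negative in general. Our main result, Theorem \ref{main}, then characterizes simplicity of $\Q(P)$ for every $P$ and shows that pure infiniteness comes with it. In particular, if $\G(P)$ is amenable, then $\Q(P)$ is simple exactly when the $*$-algebra generated by its canonical isometries is simple. As in \cite{St15}, one condition in the general characterization is analytic, namely that the full and reduced algebras agree. Example \ref{FDex} shows that it cannot be replaced by amenability.

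The preprint \cite{Hu26} proposes, for amenable isotropy, a criterion which uses only the \emph{finite} members of $\X(x)$. That condition is sufficient, but Example \ref{kleinex} shows that it is not necessary. Thus Corollary B and Theorem G of \cite{Hu26} (version of December 3, 2026) do not hold as stated. We use no result of that paper, though the relevance of the locally finite members of $\X(x)$ is already pointed out there.

The paper is arranged as follows. Section \ref{background} fixes notation. Section \ref{thinsection} proves a theorem on invariant random subgroups, on which the rest depends. Section \ref{singularsection} applies it to quasi-regular representations and to the singular ideal. We return to $\Q(P)$ in Section \ref{properties}, and Section \ref{examples} contains the examples.

\section{Background}\label{background}

All groups and semigroups are countable, and semigroups have an identity. Let $P$ be a right LCM semigroup. Its \emph{core} is
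\[
P_0=\{p\in P\mid pP\cap qP\neq\EM\text{ for all }q\in P\}.
\]
We recall the following from \cite[Sections 3 and 4.1]{St15}. The partial bijections $[p,q]\colon qb\mapsto pb$ of $P$, together with $0$, form an inverse semigroup $\s$. Let $\Omega$ be the space of \emph{tight filters}, that is, the closure of the ultrafilters in the space of filters of principal right ideals. The sets $D_p=\{\xi\in\Omega\mid pP\in\xi\}$ are nonempty, compact and open. The intersection $D_p\cap D_q$ is $D_r$ if $pP\cap qP=rP$, and is empty if $pP\cap qP=\EM$. Every nonempty open subset of $\Omega$ contains some $D_r$, because these sets form a neighbourhood base at each ultrafilter.

There is an action $\theta$ of $\s$ on $\Omega$, in which $\theta_{[p,1]}(\xi)$ is the filter generated by $\{pcP\mid cP\in\xi\}$. Let $\G(P)$ be its groupoid of germs, and let $\Theta(s)$ be the compact open bisection of all germs of $s\in\s$. By \cite[Theorem 3.7]{St15} we may identify
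\[
\Q(P)=C^*(\G(P)),
\]
with the generating isometry $v_p$ corresponding to the indicator function of $\Theta([p,1])$. The map $[p,q]\mapsto v_pv_q^*$ is a representation of $\s$. We write $A(P)$ for the linear span of the $v_pv_q^*$. This is the complex Steinberg algebra of $\G(P)$, and it embeds in $C^*_r(\G(P))$.

More generally, let $\G$ be a second countable \'etale groupoid with locally compact Hausdorff unit space $\Go$, range map $r$ and source map $d$. Put $\G_x=d^{-1}(x)$, and let $\Gamma_x$ be the isotropy group at $x$. The convolution algebra $\Cc(\G)$ is the span of the spaces $C_c(B)$, where $B$ is an open bisection. Its completion for the regular representations $\lambda_x$ on $\ell^2(\G_x)$ is $C^*_r(\G)$. The states $\omega_x(a)=\langle\lambda_x(a)\delta_x,\delta_x\rangle$ satisfy $\omega_x(a)=a(x)$ on $\Cc(\G)$. If $\omega_x(a^*a)=0$ for all $x$, then $a=0$.

We call a unit $x$ \emph{regular} if $\G_x\cap\overline{\Go}=\{x\}$. The regular units form a dense invariant set, and the singular ideal is
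\[
J=\bigcap_{x\text{ regular}}\ker\lambda_x;
\]
see \cite[Lemma 7.15 and Proposition 7.18]{KM21}. If $B$ is a compact open bisection and $x$ is regular, then $1_B|_{\Go}$ is constant near $x$. Indeed, if units in $B$ converge to $x$, they accumulate at a point of $B\cap\G_x\cap\overline{\Go}$, and so $x\in B$.

For a group $\Gamma$, let $\Sub(\Gamma)\subset\{0,1\}^\Gamma$ be the compact space of subgroups, with the conjugation action. Let $R(\Gamma)$ be the \emph{locally finite radical}, the largest locally finite normal subgroup. Local finiteness is closed under extensions, so $R(\Gamma/R(\Gamma))$ is trivial. When $D$ is trivial the next statement is Dietzmann's lemma, and the proof follows his.

\begin{lem}\label{dietzmann}
Suppose that $\Gamma$ is generated by a conjugation invariant set $C$ of elements whose orders divide some $\ell\geq1$. If $C$ is contained in finitely many right cosets of a subgroup $D$, then $D$ has finite index.
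\end{lem}
\begin{proof}
Choose a finite set $T\subset C$ with $C\subset DT$. Write a given coset as $Dc_1\cdots c_n$, with $c_i\in C$ and $n$ minimal. Replace $c_1$ by $t_1\in T$ with $Dc_1=Dt_1$, and move $t_1$ to the right end by conjugating the other factors. Repeating this with the remaining factors, we write the coset as $Dt_n\cdots t_1$ with $t_i\in T$. If some $t\in T$ occurred $\ell$ times, we could bring these occurrences together by conjugating the factors between them, and then cancel them. So $n\leq|T|(\ell-1)$, and there are finitely many cosets.
\end{proof}

In particular, a torsion element with finite conjugacy class lies in $R(\Gamma)$. It follows that
\begin{equation}\label{radical}
R(\Gamma')\subset R(\Gamma)\qquad\text{whenever }[\Gamma:\Gamma']<\infty.
\end{equation}
To see this, take $\Gamma''\subset\Gamma'$ normal and of finite index in $\Gamma$. Then $R(\Gamma')\cap\Gamma''\subset R(\Gamma'')\subset R(\Gamma)$. So the image of $R(\Gamma')$ in $\Gamma/R(\Gamma)$ is a finite group normalized by a finite index subgroup. It therefore lies in $R(\Gamma/R(\Gamma))$, which is trivial.

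\section{Thin random subgroups}\label{thinsection}

For $g\in\Gamma$, let $\chi_g$ be the indicator function of $\{X\in\Sub(\Gamma)\mid g\in X\}$. The conjugation action satisfies $h\chi_g=\chi_{hgh^{-1}}$. We use the convention $1/\infty=0$.

\begin{defn}
A Borel probability measure $\mu$ on $\Sub(\Gamma)$ is \emph{thin} if there is $M\geq1$ such that
\[
\mu(\{X\mid H\subset X\})\leq M/|H|
\]
for every finitely generated subgroup $H$.
\end{defn}

The locally finite subgroups form a closed subset of $\Sub(\Gamma)$, and every thin measure is supported on it. Thinness says that elements which often lie in a common $X$ generate a small group. Our first lemma converts this into commutation relations.

Fix a free ultrafilter $\U$ on $\NN$. We say that a property holds for \emph{most} $(n_1,\dots,n_k)$ if it holds on a set in the product ultrafilter $\U^{\otimes k}$: for $\U$-almost all $n_1$, it holds for $\U$-almost all $n_2$, and so on. If $a<b$, a property of $(n_a,n_b)$ holds for most $k$-tuples exactly when it holds for most pairs.

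\begin{lem}\label{commute}
Let $\mu$ be thin, and let $(x_n)$ be a sequence in $\Gamma$ with $\chi_{x_n}\to f$ weakly in $L^2(\mu)$. Let $C\subset\Gamma$ and $\delta>0$ satisfy $\int f\chi_y\,d\mu\geq\delta$ for all $y\in C$. Then $C$ is contained in finitely many right cosets of the subgroup
\[
D=\{g\in\Gamma\mid g\text{ commutes with }x_n^{-1}x_{n'}\text{ for most }(n,n')\}.
\]
\end{lem}
\begin{proof}
Choose integers $m,k,L,N$, in this order, with
\[
m\geq4/\delta,\qquad k>m,\quad 2^k>4M,\qquad L>4M\delta^{-k},\qquad N>mk^2L.
\]
It suffices to show that among any $y_1,\dots,y_N\in C$, two lie in the same right coset of $D$.

Put $\varphi=\frac1N\sum_j\chi_{y_j}$. By Jensen's inequality $\int f^k\varphi^k\,d\mu\geq\delta^k$. Taking iterated limits, we see that most $(n_1,\dots,n_k)$ satisfy
\[
\int\chi_{x_{n_1}}\cdots\chi_{x_{n_k}}\varphi^k\,d\mu>\delta^k/2.
\]
Fix such a tuple. Choose $j_1,\dots,j_k$ independently and uniformly from $\{1,\dots,N\}$, and put $H_l=\langle x_{n_1},\dots,x_{n_k},y_{j_1},\dots,y_{j_l}\rangle$ for $0\leq l\leq k$. Expanding $\varphi^k$ and using thinness gives
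\begin{equation}\label{lower}
M\,\mathbb E\big(1/|H_k|\big)>\delta^k/2.
\end{equation}

We claim that there is a subgroup $H\supset H_0$ with $|H|\leq L$ such that $[\langle H,y_j\rangle:H]\leq m$ for at least $N/m$ indices $j$. Suppose not. Let $w(H)=1/|H|$ if $|H|\leq L$, and let $w(H)=0$ otherwise. Then
\[
\frac1N\sum_jw(\langle H,y_j\rangle)\leq\frac2m\,w(H)\qquad\text{for every }H\supset H_0.
\]
Hence $\mathbb E\,w(H_k)\leq(2/m)^k$, and so
\[
M\,\mathbb E\big(1/|H_k|\big)\leq M(2/m)^k+M/L<\delta^k/2.
\]
This contradicts \eqref{lower} and proves the claim.

Let $j$ be one of the indices in the claim. Since $k>m$, two of the cosets $x_{n_a}y_jH$ coincide. So there are $a<b$ and $h\in H$ with $y_j^{-1}x_{n_a}^{-1}x_{n_b}y_j=h$. There are at most $k^2L<N/m$ triples $(a,b,h)$, so two indices $i\neq j$ give the same triple. Then $y_jy_i^{-1}$ commutes with $x_{n_a}^{-1}x_{n_b}$.

There are only finitely many possibilities for $(i,j,a,b)$, so one of them occurs for most $(n_1,\dots,n_k)$. For this choice $y_jy_i^{-1}\in D$.
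\end{proof}

Bader, Duchesne and L\'ecureux \cite{BDL16} proved that amenable invariant random subgroups lie in the amenable radical. We need an analogue for the locally finite radical. The proof uses two classical facts. The first is Selberg's lemma: a finitely generated subgroup of $GL_n(\CC)$ has a torsion-free subgroup of finite index. The second is that if a unitary representation on a separable Hilbert space has no nonzero finite-dimensional subrepresentation, then $0$ is in the weak operator closure of its image \cite[Theorem 2.23]{KL16}.

\begin{theo}\label{thin}
If $\mu$ is a thin conjugation invariant measure on $\Sub(\Gamma)$, then $X\subset R(\Gamma)$ for $\mu$-almost every $X$.
\end{theo}
\begin{proof}
For $t>0$, let $I(t)$ be the following statement: for every group $\Gamma$ and every thin invariant measure $\mu$ on $\Sub(\Gamma)$, each $s$ with $\int\chi_s\,d\mu\geq t$ lies in $R(\Gamma)$. We must prove $I(t)$ for all $t>0$. It is vacuous for $t>1$, so it is enough to deduce $I(t)$ from $I(3t/2)$.

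Suppose that $s$ is a counterexample to $I(t)$. Some finite set $S$ of conjugates of $s$ generates an infinite group, and we take $|S|$ minimal. Replace $\Gamma$ by $\langle S\rangle$, and replace $\mu$ by its image under $X\mapsto X\cap\langle S\rangle$, which is again thin and invariant. No $y\in S$ lies in $R(\Gamma)$. Otherwise $\Gamma/R(\Gamma)$ would be a quotient of the finite group $\langle S\setminus\{y\}\rangle$, and $\Gamma$ would be finite. Let $C$ be the set of conjugates of elements of $S$. Then
\[
C\cap R(\Gamma)=\EM,\qquad \int\chi_y\,d\mu\geq t\quad\text{for all }y\in C,
\]
and by thinness the elements of $C$ have bounded order. From now on $s$ denotes a fixed element of $S$.

\emph{Step 1: finite-dimensional representations of $\Gamma$ have finite image.} Let $\rho$ be such a representation. By Selberg's lemma, the torsion subgroups of $\rho(\Gamma)$ have order at most some $m$. So $|\rho(X)|\leq m$ almost surely. Each element of $\rho(C)$ lies in $\rho(X)$ with probability at least $t$, whence $|\rho(C)|\leq m/t$. By Lemma \ref{dietzmann}, $\rho(\Gamma)$ is finite.

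\emph{Step 2: overlap.} Let $\Gamma_n$ be the intersection of the subgroups of index at most $n$. It is normal, and it has finite index because $\Gamma$ is finitely generated. Let $E_n$ be the conditional expectation of $L^2(\mu)$ onto the $\Gamma_n$-invariant functions. These projections commute with $\Gamma$ and increase to a projection $E$.

Let $y\in C$ and put $U=\{E_n\chi_y>3t/2\}$. Since $y\chi_y=\chi_y$, the set $U$ is invariant modulo null sets under $\Gamma'=\langle\Gamma_n,y\rangle$. Suppose $\mu(U)>0$. The image of $\mu(\,\cdot\mid U)$ in $\Sub(\Gamma')$ is thin and invariant, and it gives $\chi_y$ integral at least $3t/2$. By $I(3t/2)$ and \eqref{radical} we get $y\in R(\Gamma)$, which is false. Therefore $0\leq E\chi_y\leq3t/2$ for all $y\in C$.

Put $f=E\chi_s$. Integrating the inequality $(3t/2-f)(3t/2-E\chi_y)\geq0$ gives
\begin{equation}\label{overlap}
\int f\chi_y\,d\mu=\int f\,E\chi_y\,d\mu\geq\frac{3t^2}{4}\qquad\text{for all }y\in C.
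\end{equation}

\emph{Step 3: a sequence of conjugates.} Let $Z$ be the preimage in $\Gamma$ of the centralizer of $sR(\Gamma)$ in $\Gamma/R(\Gamma)$. It has infinite index, since $sR(\Gamma)$ is a nontrivial torsion element of a group with trivial locally finite radical. The representation of $\Gamma$ on
\[
(1-E)L^2(\mu)\oplus\ell^2(\Gamma/Z)
\]
has no nonzero vector fixed by any $\Gamma_n$. By Step 1 it has no nonzero finite-dimensional subrepresentation, and so neither does its restriction to any $\Gamma_n$. We can therefore choose $h_n\in\Gamma_n$ tending weakly to $0$ in this representation.

Put $x_n=h_nsh_n^{-1}$. Since $\|h_nf-f\|_2\leq2\|f-E_nf\|_2\to0$, we have $\chi_{x_n}\to f$ weakly. Since $h_n\delta_Z\to0$ weakly, each coset of $R(\Gamma)$ contains $x_n$ for only finitely many $n$.

\emph{Step 4: the contradiction.} By \eqref{overlap} and Lemmas \ref{commute} and \ref{dietzmann}, the subgroup $D$ of Lemma \ref{commute} has finite index. It is therefore finitely generated. So, for most $(n,n')$, the element $x_n^{-1}x_{n'}$ centralizes $D$ and has finite conjugacy class. For most $(n,n')$ we also have $\int\chi_{x_n}\chi_{x_{n'}}\,d\mu>0$, because $\int f^2\,d\mu>0$. Then $\langle x_n,x_{n'}\rangle$ is finite by thinness. Hence $x_n^{-1}x_{n'}\in R(\Gamma)$ for most $(n,n')$. In particular this holds for one $n$ and infinitely many $n'$, contrary to Step 3.
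\end{proof}

For non-amenable groups an invariant measure may not be available. An extreme point argument, adapted from \cite{BDL16}, provides a substitute.

\begin{prop}\label{convex}
Let $\M$ be a nonempty, weak$^*$ compact, convex, conjugation invariant set of thin measures on $\Sub(\Gamma)$. Then there are $\mu\in\M$ and a locally finite subgroup $\Lambda$ such that $X\subset\Lambda$ for $\mu$-almost every $X$. If $\Gamma$ is amenable, we may take $\Lambda=R(\Gamma)$.
\end{prop}
\begin{proof}
If $\Gamma$ is amenable, apply Theorem \ref{thin} to a fixed point of $\M$. In general, by Zorn's lemma we may assume that $\M$ is minimal among sets with the stated properties. Let
\[
W=\{(X,\nu)\in\Sub(\Gamma)\times\M\mid g\nu=\nu\text{ for all }g\in X\}.
\]
This is a compact metrizable $\Gamma$-space. A locally finite group has a fixed point in $\M$, so every measure in $\M$ is the first marginal of a probability measure on $W$.

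Consider the probability measures $m$ on $W$ whose first marginal $\alpha(m)$ lies in $\M$. They form a nonempty compact convex invariant set. Let $\beta(m)\in\M$ be the barycentre of the second marginal. The map $(\alpha+\beta)/2$ is continuous, affine and equivariant, so by minimality its image is $\M$.

Let $\mu$ be an extreme point of $\M$, and choose $m$ with $\mu=(\alpha(m)+\beta(m))/2$. Then $\alpha(m)=\beta(m)=\mu$. As $\mu$ is extreme, the second marginal of $m$ is the point mass at $\mu$. Thus $\mu$-almost every $X$ is contained in the stabilizer $\Gamma_\mu$ of $\mu$. So $\mu$ is a thin invariant measure on $\Sub(\Gamma_\mu)$, and Theorem \ref{thin} allows us to take $\Lambda=R(\Gamma_\mu)$.
\end{proof}

\section{Vanishing of the singular ideal}\label{singularsection}

\subsection{Quasi-regular representations}

Let $\X\subset\Sub(\Gamma)$ be conjugation invariant, and let $\pi_\X$ be the direct sum of the representations $\lambda_{\Gamma/X}$ on $\ell^2(\Gamma/X)$, for $X\in\X$.

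\begin{defn}
We say that $\X$ is \emph{faithful for $\Gamma$} if $\pi_\X$ is injective on $\CC\Gamma$. Equivalently, no nonzero $c\in\CC\Gamma$ sums to zero over every coset $gX$ with $g\in\Gamma$ and $X\in\X$. We say that $(\Gamma,\X)$ satisfies \emph{condition} (F) if there is a locally finite subgroup $\Lambda\subset\Gamma$ such that
\[
\X_\Lambda=\{X\in\X\mid X\subset\Lambda\}
\]
is faithful for $\Lambda$.
\end{defn}

Let $\lambda$ be the left regular representation of $\Gamma$, and let $\tau$ be the canonical trace on $\lambda(\Gamma)''$. For a finite set $T\subset\Gamma$, let $p_T\in\lambda(\Gamma)''$ be the projection onto the vectors fixed by $\lambda(T)$. If $\langle T\rangle$ is finite, $p_T$ is the average of $\lambda$ over $\langle T\rangle$, and otherwise $p_T=0$. In both cases $\tau(p_T)=1/|\langle T\rangle|$.

\begin{lem}\label{split}
Let $(\zeta_h)_{h\in\Gamma}$ be an orthonormal family in a Hilbert space, and let $(u_g)_{g\in\Gamma}$ be bounded operators with $u_g^*\zeta_h=\zeta_{g^{-1}h}$. Let $T_1,\dots,T_m\subset\Gamma$ be finite. Suppose that $\zeta_e=\eta_1+\dots+\eta_m$, where $u_g\eta_j=\eta_j$ for $g\in T_j$. Then $p_{T_1}\vee\dots\vee p_{T_m}=1$.
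\end{lem}
\begin{proof}
The functions $\xi_j(h)=\langle\eta_j,\zeta_h\rangle$ lie in $\ell^2(\Gamma)$ and sum to $\delta_e$. For $g\in T_j$ we have $\xi_j(h)=\langle u_g\eta_j,\zeta_h\rangle=\xi_j(g^{-1}h)$. So $\bigvee_jp_{T_j}$ fixes $\delta_e$, and hence has trace $1$.
\end{proof}

\begin{theo}\label{groups}
Let $\X\subset\Sub(\Gamma)$ be nonempty, closed and conjugation invariant. The following are equivalent:
\begin{enumerate}
\item[(a)] $\lambda$ is weakly contained in $\pi_\X$;
\item[(b)] $\bigvee_{X\in\X}p_{X\cap F}=1$ for every finite $F\subset\Gamma$;
\item[(c)] $(\Gamma,\X)$ satisfies (F).
\end{enumerate}
If $\Gamma$ is amenable, then we may take $\Lambda=R(\Gamma)$ in (F), and these conditions are also equivalent to
\begin{enumerate}
\item[(d)] $\X$ is faithful for $\Gamma$.
\end{enumerate}
\end{theo}
\begin{proof}
When a finite set $F$ is given, we let $S_1,\dots,S_m$ be the distinct sets $X\cap F$ with $X\in\X$.

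(a)$\Rightarrow$(b). The trace $\tau$ defines a state on the C*-algebra generated by $\pi_\X(\Gamma)$. Extend it to a state on all bounded operators, with GNS representation $\sigma$ and cyclic vector $\zeta$. Let $e_j$ be the projection onto the span of the basis vectors $\delta_{gX}$ with $gXg^{-1}\cap F=S_j$. Then $\sum_je_j=1$, and $\pi_\X(g)e_j=e_j$ for $g\in S_j$. Apply Lemma \ref{split} with $u_g=\sigma(\pi_\X(g))$, $\zeta_h=u_h\zeta$ and $\eta_j=\sigma(e_j)\zeta$.

(b)$\Rightarrow$(c). Let $\M$ be the set of probability measures $\mu$ on $\X$ such that
\begin{equation}\label{capacity}
\mu(\{X\mid T_i\subset X\text{ for some }i\})\leq\tau(p_{T_1}\vee\dots\vee p_{T_n})
\end{equation}
for all finite sets $T_1,\dots,T_n\subset\Gamma$. The sets being measured are clopen, so $\M$ is compact. It is also convex and invariant, and the case $n=1$ shows that its members are thin.

To see that $\M\neq\EM$ we use the greedy construction of Edmonds \cite{Ed70}. Given $F$, choose $X_j\in\X$ with $X_j\cap F=S_j$. Put $q_0=0$ and $q_j=p_{S_1}\vee\dots\vee p_{S_j}$. By (b),
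\[
\mu_F=\sum_{j=1}^m\big(\tau(q_j)-\tau(q_{j-1})\big)\delta_{X_j}
\]
is a probability measure. For projections $p$ and $q$, the quantity $\tau(q\vee p)-\tau(q)=\tau(p)-\tau(p\wedge q)$ decreases as $q$ increases. Hence for any $I\subset\{1,\dots,m\}$, replacing $q_{j-1}$ by the join of the $p_{S_i}$ with $i\in I$ and $i<j$, and telescoping, gives
\[
\sum_{j\in I}\big(\tau(q_j)-\tau(q_{j-1})\big)\leq\tau\Big(\bigvee_{j\in I}p_{S_j}\Big).
\]
Since $T\subset S_j$ implies $p_{S_j}\leq p_T$, the measure $\mu_F$ satisfies \eqref{capacity} whenever all the $T_i$ lie in $F$. Any limit point of the $\mu_F$, as $F$ increases to $\Gamma$, belongs to $\M$.

Let $\mu$ and $\Lambda$ be given by Proposition \ref{convex}, so that $\mu(\X_\Lambda)=1$. Suppose that $c\in\CC\Lambda$ sums to zero over all left cosets of members of $\X_\Lambda$. Let $H$ be the finite group generated by the support of $c$, and let $T_1,\dots,T_n$ be the groups $X\cap H$ with $X\in\X_\Lambda$. Then $\lambda(c)p_{T_i}=0$ for each $i$. The left side of \eqref{capacity} equals $1$, so $\bigvee_ip_{T_i}=1$ and $c=0$.

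(c)$\Rightarrow$(a). The representation $\pi_{\X_\Lambda}$ of $\Lambda$ is injective, and hence isometric, on the finite-dimensional C*-algebra $\CC H$ for every finite subgroup $H\subset\Lambda$. It therefore weakly contains the regular representation of $\Lambda$. Inducing to $\Gamma$ preserves weak containment and gives (a).

Clearly (a) implies (d). Finally, let $\Gamma$ be amenable and suppose that (b) fails for $F$, so that $q=\bigvee_jp_{S_j}$ has $\tau(q)<1$. We count dimensions along a left F{\o}lner sequence of sets $K$, as in \cite{El03}. Put $H_j=\langle S_j\rangle$, and let $V\subset\CC^K$ be spanned by the indicator functions of the sets $H_jg\cap K$.

A coset $H_jg$ which meets $K$ but is not contained in $K$ contains some $k\in K$ with $(S_j\cup S_j^{-1})k\not\subset K$. There are $o(|K|)$ such cosets. The cosets contained in $K$ span a subspace of $\CC^K\cap q\ell^2(\Gamma)$. If $q'\leq q$ is the projection onto this subspace, then its dimension is
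\[
\sum_{k\in K}\langle q'\delta_k,\delta_k\rangle\leq\sum_{k\in K}\langle q\delta_k,\delta_k\rangle=\tau(q)|K|.
\]
So $\dim V<|K|$ for some $K$, and there is a nonzero $c\in\CC^K$ orthogonal to $V$. It sums to zero over each $H_jg$, and hence over each $Xg$ with $X\in\X$. As $\X$ is conjugation invariant, these are also all the left cosets of its members. Thus (d) fails.
\end{proof}

We do not know whether $\Lambda$ can always be taken normal when $\Gamma$ is not amenable. This will not be needed.

\subsection{\'Etale groupoids}

Let $\G$ be as in Section \ref{background} and fix a unit $x$. For each $g\in\Gamma_x$ choose an open bisection $B_g$ containing $g$, with $B_e\subset\Go$. For $y\in\Go$ put
\[
X_y=\{g\in\Gamma_x\mid y\in B_g\}.
\]
Following \cite{Hu25}, let $\X(x)$ be the set of limits in $\{0,1\}^{\Gamma_x}$ of sequences $X_{y_n}$, where the $y_n$ are regular units converging to $x$. This set is nonempty and closed.

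Two open bisections containing $g$ agree over a neighbourhood of $x$, so $\X(x)$ does not depend on the choices. Comparing $B_gB_h$ with $B_{gh}$, and $B_g^{-1}$ with $B_{g^{-1}}$, shows that its members are subgroups. Replacing $y_n$ by $r(B_gy_n)$ shows that it is conjugation invariant. In the same way, the pair $(\Gamma_x,\X(x))$ depends up to isomorphism only on the orbit of $x$. If $x$ is regular, then $\X(x)$ consists of the trivial subgroup alone. Finally, compactness gives the following property.
\begin{enumerate}
\item[($*$)] For each finite $F\subset\Gamma_x$ there is an open neighbourhood $V$ of $x$ such that, for every regular $y\in V$, we have $X_y\cap F=X\cap F$ for some $X\in\X(x)$.
\end{enumerate}

Reductions to isotropy groups of the kind used in the next proof are due to Hume \cite[Theorems A, B and F]{Hu25}. We give direct arguments, so that the proof depends only on Theorem \ref{groups}.

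\begin{theo}\label{singular}
Let $\G$ be a second countable \'etale groupoid with locally compact Hausdorff unit space.
\begin{enumerate}
\item $J=0$ if and only if $(\Gamma_x,\X(x))$ satisfies (F) for every unit $x$.
\item $J\cap\Cc(\G)=0$ if and only if $\X(x)$ is faithful for $\Gamma_x$ for every unit $x$. If $\G$ is ample, the same holds with the Steinberg algebra in place of $\Cc(\G)$.
\item If all isotropy groups are amenable, then $J=0$ if and only if $J\cap\Cc(\G)=0$.
\end{enumerate}
\end{theo}
\begin{proof}
Fix $x$ and write $\Gamma=\Gamma_x$. Choose $f_g\in C_c(B_g)$ with $0\leq f_g\leq1$ and $f_g=1$ near $g$. Restriction to $\Gamma$ defines a linear map $\rho\colon\Cc(\G)\to\CC\Gamma$ with $\rho(f_g^*af_h)=g^{-1}\rho(a)h$.

Let $X=\lim X_{y_n}\in\X(x)$, with $y_n\to x$ regular. We claim that
\begin{equation}\label{limitstate}
\lim_na(y_n)=\sum_{g\in X}a(g)=\langle\lambda_{\Gamma/X}(\rho(a))\delta_X,\delta_X\rangle\qquad\text{for }a\in\Cc(\G).
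\end{equation}
We may assume that $a\in C_c(B)$ for an open bisection $B$. If $B$ contains some $g\in X$, then $y_n\in B$ eventually and $y_n\to g$ in $B$, which gives the claim. Suppose instead that $B\cap X=\EM$. If $a(y_n)\neq0$ infinitely often, then a subsequence of $(y_n)$ converges in $B$ to some $g\in\Gamma$. This subsequence is eventually in $B_g$, so $g\in X$, a contradiction. This proves \eqref{limitstate}.

Thus the states $\omega_{y_n}$ converge to a positive functional $\omega_X$ on $C^*_r(\G)$ which vanishes on $J$. For $c\in\CC\Gamma$ put $\tilde c=\sum_gc(g)f_g$. Then
\begin{equation}\label{vectorstate}
\omega_X(\tilde c^*a\tilde c)=\langle\lambda_{\Gamma/X}(\rho(a))c\delta_X,c\delta_X\rangle\qquad\text{for }a\in\Cc(\G).
\end{equation}
The left side is a positive functional of $a$ which vanishes on $J$. Evaluating it on an approximate unit from $C_c(\Go)$ shows that its norm is $\|c\delta_X\|^2$.

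1. Suppose that (F) holds at $x$. By Theorem \ref{groups}, $\tau$ is a pointwise limit on $\CC\Gamma$ of convex combinations of states given by unit vectors $c\delta_X$. Since $\omega_x=\tau\circ\rho$ on $\Cc(\G)$, equation \eqref{vectorstate} shows that $\omega_x$ is a weak$^*$ limit of states vanishing on $J$. So $\omega_x(J)=0$. If this holds for every $x$, then $J=0$.

Conversely, suppose that $J=0$. Then $C^*_r(\G)$ acts faithfully on $\mathcal H=\bigoplus_{y\text{ regular}}\ell^2(\G_y)$. Extend $\omega_x$ to a state on $B(\mathcal H)$, with GNS representation $\sigma$ and cyclic vector $\zeta$. For $a\in\Cc(\G)$ we have
\[
\|\sigma(a)\zeta\|^2=\sum_{\gamma\in\G_x}|a(\gamma)|^2.
\]
It follows that the vectors $\zeta_h=\sigma(f_h)\zeta$ are orthonormal and that $\sigma(f_g)^*\zeta_h=\zeta_{g^{-1}h}$. Also $\zeta_e=\zeta$, since $\omega_x(f_e)=1$.

Given a finite $F\subset\Gamma$, take $V$ as in ($*$), so small that $f_g=1$ on $B_gV$ for $g\in F$. Let $S_1,\dots,S_m$ be the distinct sets $X\cap F$ with $X\in\X(x)$. Let $e_j\in B(\mathcal H)$ be the projection onto the span of those $\delta_\gamma$ with $r(\gamma)\in V$ and $X_{r(\gamma)}\cap F=S_j$. Then $f_ge_j=e_j$ for $g\in S_j$. Each $r(\gamma)$ is regular, so the projection $\sum_je_j$ dominates every $\phi\in C_c(V)$ with $0\leq\phi\leq1$. Taking $\phi(x)=1$ gives $\zeta=\sum_j\sigma(e_j)\zeta$. Lemma \ref{split} now gives condition (b) of Theorem \ref{groups}, and so (F) holds at $x$.

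2. Let $a\in J\cap\Cc(\G)$ be nonzero, and choose $x$ with $\omega_x(a^*a)>0$. Then $\rho(a^*a)\neq0$. By \eqref{vectorstate} and polarization, $\lambda_{\Gamma/X}(\rho(a^*a))=0$ for all $X\in\X(x)$. So $\X(x)$ is not faithful.

Conversely, let $c\in\CC\Gamma$ be nonzero, with support $T$, and suppose that it sums to zero over all cosets of members of $\X(x)$. Take $V$ as in ($*$) for $F=T^{-1}T$. Shrink $V$ so that, for all $g,h\in T$ and $y\in V$, we have $y\in d(B_g)$, $f_g(B_gy)=1$, and
\[
B_gy=B_hy\iff h^{-1}g\in X_y.
\]
Choose $\phi\in C_c(V)$ with $\phi(x)=1$, and put $a=\tilde c\phi$. Then $\rho(a)=c\neq0$. Suppose that $y=r(\gamma)$ is regular. If $y\notin V$, then $a\delta_\gamma=0$. If $y\in V$, then each coefficient of $a\delta_\gamma$ is $\phi(y)$ times the sum of $c$ over a coset of some $X\in\X(x)$, so again $a\delta_\gamma=0$. Hence $a\in J$. If $\G$ is ample, we may take $\phi$ and the $f_g$ to be indicator functions.

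3. This follows from parts 1 and 2 and the equivalence of (c) and (d) in Theorem \ref{groups}.
\end{proof}

\section{Properties of $\Q(P)$}\label{properties}

\subsection{Two conditions on $P$}

We say that $P$ \emph{satisfies} (F) if $(\Gamma_\xi,\X(\xi))$ does for every tight filter $\xi$. This is automatic under (H), since then every unit is regular. To see that it is an algebraic condition on $P$, we describe $\X(\xi)$ directly.

Say that $[p,q]\in\s$ is \emph{trivial on} $t\in P$ if $t=pb=qb$ for some $b\in P$. This property passes to right multiples of $t$. A unit $\eta$ lies in $\Theta(s)$ exactly when $\eta\in D_t$ for some $t$ on which $s$ is trivial. For each $g\in\Gamma_\xi$ choose $s_g\in\s$ whose germ at $\xi$ is $g$, with $s_e=[1,1]$.

\begin{lem}
A set $X\subset\Gamma_\xi$ belongs to $\X(\xi)$ if and only if the following holds. For every finite $F\subset\Gamma_\xi$, every $aP\in\xi$ and all $c_1P,\dots,c_nP\notin\xi$, there is $t\in aP$ such that
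\begin{enumerate}
\item $tP\cap c_iP=\EM$ for all $i$,
\item $s_g$ is trivial on $t$ for each $g\in F\cap X$, and
\item $s_g$ is trivial on no element of $tP$ for each $g\in F\setminus X$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $B_g=\Theta(s_g)$. The sets $V=D_a\setminus\bigcup_iD_{c_i}$ form a neighbourhood base at $\xi$. If $t$ is as in the statement, then $D_t\subset V$, and $X_\eta\cap F=X\cap F$ for all $\eta\in D_t$. Since $D_t$ contains regular units, the condition is sufficient.

Conversely, if $X\in\X(\xi)$, then $X_\eta\cap F=X\cap F$ for some regular $\eta\in V$. The same equality holds at all units near $\eta$, and so on some $D_t\subset V$. This gives 1 and 3. Replacing $t$ by a right multiple finitely many times gives $t\in aP$ and 2.
\end{proof}

The second condition expresses topological freeness. It takes the place of condition (EP) in \cite{St15}.
\begin{enumerate}
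\item[(TF)] For all $p,q\in P_0$ there is $c\in P$ such that $pc=qc$ or $pcP\cap qcP=\EM$.
\end{enumerate}
The reduction to the core in the next lemma follows the idea of \cite[Proposition 4.7]{St15}, but does not need (H).

\begin{lem}\label{compress}
Suppose that $P$ satisfies (TF). Then for every $a\in A(P)$ and every regular $\eta\in\Omega$ there is $t\in P$ with $v_t^*av_t=\omega_\eta(a)1$.
\end{lem}
\begin{proof}
We first show that the conclusion of (TF) holds for all $p,q\in P$. Suppose that $pcP\cap qcP\neq\EM$ for every $c$. Write $pP\cap qP=rP$, with $r=pp'=qq'$. Each set $pcP\cap qcP$ lies in $rP$, so by left cancellation $cP$ meets both $p'P$ and $q'P$. Hence $p',q'\in P_0$. Moreover $qq'cP=pp'cP$ meets $qp'cP$, so $q'cP\cap p'cP\neq\EM$ for every $c$. By (TF) there is $c$ with $p'c=q'c$. Then $p(p'c)=qq'c=q(p'c)$, as required.

Now let $p,q\in P$, and choose $c$ with $pc=qc$ or $pcP\cap qcP=\EM$. Then
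\[
v_{qc}^*(v_pv_q^*)v_{qc}=v_{qc}^*v_{pc}\in\{0,1\}.
\]
Write $a=\sum_i\alpha_iv_{p_i}v_{q_i}^*$. Since $\eta$ is regular, $a$ takes the constant value $\omega_\eta(a)$ on some $D_t$. Each $v_t^*v_{p_i}v_{q_i}^*v_t$ is zero or of the form $v_pv_q^*$. Replacing $t$ by a right multiple once for each $i$, we arrange that all these elements lie in $\{0,1\}$. Then $v_t^*av_t$ is a scalar. Its value at any unit $\zeta$ is $a(\theta_{[t,1]}(\zeta))=\omega_\eta(a)$.
\end{proof}

\begin{lem}\label{notTF}
If (TF) fails, then neither $A(P)$ nor $\Q(P)$ is simple.
\end{lem}
\begin{proof}
Take $p,q$ with $pc\neq qc$ and $pcP\cap qcP\neq\EM$ for all $c$. The first property says that $[p,1]$ and $[q,1]$ have different germs at every point, so $v_p\neq v_q$. By the second, for each ultrafilter $\xi$, every member of $\theta_{[p,1]}(\xi)$ meets every member of $\theta_{[q,1]}(\xi)$. These ultrafilters are therefore equal, and by density $\theta_{[p,1]}=\theta_{[q,1]}$. So $v_p-v_q$ lies in the kernel of the unital representation of $C^*(\G(P))$ on $\ell^2(\Omega)$ given by the action of $\G(P)$ on its units.
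\end{proof}

\subsection{Simplicity and pure infiniteness}

The algebraic case is essentially known \cite{CEPSS19,SS21}. We record it in our notation.

\begin{prop}\label{algsimple}
The algebra $A(P)$ is simple if and only if $P$ satisfies (TF) and $\X(\xi)$ is faithful for $\Gamma_\xi$ for every $\xi\in\Omega$.
\end{prop}
\begin{proof}
By Theorem \ref{singular}, the second condition says that $J\cap A(P)=0$. Since $1\notin J$, necessity follows from this and Lemma \ref{notTF}. For sufficiency, let $a\in A(P)$ be nonzero. Then $a\notin J$, and since the regular units form an invariant set, $\omega_\eta(a^*a)>0$ for some regular $\eta$. By Lemma \ref{compress}, the ideal generated by $a$ contains $1$.
\end{proof}

We can now prove our main result.

\begin{theo}\label{main}
Let $P$ be a right LCM semigroup. Then $\Q(P)$ is simple if and only if
\begin{enumerate}
\item the canonical map $\Q(P)\to C^*_r(\G(P))$ is injective,
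\item $P$ satisfies (TF), and
\item $P$ satisfies (F).
\end{enumerate}
In this case $\Q(P)$ is purely infinite if $P\neq P_0$, and $\Q(P)=\CC$ if $P=P_0$.

If the isotropy groups of $\G(P)$ are amenable, then 2 and 3 together are equivalent to simplicity of $A(P)$. In particular, if $\G(P)$ is amenable, then $\Q(P)$ is simple if and only if $A(P)$ is simple.
\end{theo}
\begin{proof}
If $\Q(P)$ is simple, then 1 holds and the proper ideal $J$ is zero. Condition 3 follows from Theorem \ref{singular}, and condition 2 from Lemma \ref{notTF}.

Conversely, assume 1, 2 and 3. Then $\Q(P)=C^*_r(\G(P))$, and $J=0$ by Theorem \ref{singular}. Let $a\in\Q(P)$ be positive and nonzero. After scaling, $\omega_\eta(a)=1$ for some regular $\eta$. Choose $a'\in A(P)$ with $\|a-a'\|<1/4$. By Lemma \ref{compress} there is $t$ with $v_t^*a'v_t=\omega_\eta(a')1$, and so
\[
\|v_t^*av_t-1\|<1/2.
\]
Thus $v_t^*av_t$ is invertible, and $z^*az=1$ for some $z\in\Q(P)$. It follows that $\Q(P)$ is simple, and that it is purely infinite unless it equals $\CC$.

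If $P\neq P_0$, then $\Q(P)$ contains two isometries with orthogonal ranges, so it is not $\CC$. If $P=P_0$, then $\Omega$ is a point and every $v_c$ is unitary. For each $p$, (TF) gives $c$ with $pc=c$, so $v_p=1$.

The statement about amenable isotropy follows from Theorem \ref{groups} and Proposition \ref{algsimple}. An amenable groupoid has amenable isotropy groups, and its full and reduced C*-algebras agree; see \cite{BGHL25} for the non-Hausdorff case.
\end{proof}

\section{Examples}\label{examples}

\subsection{Self-similar groups}

Let $(G,Y)$ be a self-similar group over a finite alphabet $Y$. Its Nekrashevych algebra is $\Q(P)$ for the Zappa-Sz\'ep product $P=Y^*\bowtie G$ \cite[Theorem 6.7]{BRRW14}, and $A(P)$ is the complex algebra with the same generators and relations. By Theorem \ref{main}, whenever the groupoid is amenable, one of these algebras is simple if and only if the other is. For contracting groups this is the main theorem of \cite{GNSV25}.

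\subsection{Semigroups from permutation actions}

Let a group $\Gamma$ act on a countably infinite set $Y$. Let $P_Y$ be the monoid generated by $\Gamma$ and $Y$, in which the product of $g\in\Gamma$ and $y\in Y$ is the letter $g\cdot y$. This is a Zappa-Sz\'ep product over an infinite alphabet in which all restrictions to letters are trivial. Self-similar actions on infinite alphabets are also a source of examples in \cite{SS21,MS25}.

Each element of $P_Y$ is uniquely of the form $wg$, with $w\in Y^*$ and $g\in\Gamma$. The principal right ideals are the sets $wP_Y$, and any two are nested or disjoint. So $P_Y$ is right LCM, with core $\Gamma$. Let $\X_Y$ be the set of limits of stabilizers of sequences of distinct points of $Y$.

\begin{lem}\label{PY}
The algebra $A(P_Y)$ is simple if and only if $\X_Y$ is faithful for $\Gamma$. The singular ideal of $\G(P_Y)$ is zero if and only if $(\Gamma,\X_Y)$ satisfies (F).
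\end{lem}
\begin{proof}
Condition (TF) holds with $c$ any letter. As $Y$ is infinite, $\Omega$ consists of all finite and infinite words. Every germ at an infinite word is the germ of some $[w,w']$ with $w,w'\in Y^*$, and $\Theta([w,w'])$ contains no units unless $w=w'$. So infinite words are regular.

Every finite word lies in the orbit of the empty word, whose isotropy group is $\Gamma$. A word with first letter $y$ lies in $\Theta([g,1])$ exactly when $g\cdot y=y$. Basic neighbourhoods of the empty word are obtained by excluding finitely many first letters. Hence the family of subgroups at the empty word is $\X_Y$. Now apply Proposition \ref{algsimple} and Theorem \ref{singular}.
\end{proof}

\begin{ex}\label{kleinex}
{\bf Finite subgroups do not suffice.}
Let $K$ be the Klein four-group and let $\Gamma=\bigoplus_\NN K$. Let $\X$ consist of the subgroups $\bigoplus_nL_n$, where each $L_n\subset K$ has order two. This family is closed and invariant, and has no finite member. Every character of $K$ is trivial on a subgroup of order two, so every character of $K^n$ is trivial on some $L_1\times\dots\times L_n$. Hence $\pi_\X$ is injective on each $\CC[K^n]$, and so weakly contains $\lambda$.

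Let $Y$ be the disjoint union of infinitely many copies of each $\Gamma/X$, for $X$ in a countable dense subset of $\X$. Then $\X_Y=\X$. So $\G(P_Y)$ has amenable isotropy groups and zero singular ideal, although the family at the empty word contains no finite subgroup.
\end{ex}

\begin{ex}\label{freeex}
{\bf $A(P)$ can be simple while $C^*_r(\G(P))$ is not.}
Let $\Gamma$ be free on $g_1,g_2,g_3$. We construct a transitive action through its Schreier graph. Begin with a ray whose edge labels form an infinite reduced word containing every finite reduced word infinitely often. At each vertex declare two generators \emph{active}, including those which label its edges, and attach a loop labelled by the third. For each missing edge of an active generator, attach a new vertex. At the new vertex declare this generator and one other active, and attach a loop for the third. Continuing indefinitely produces a Schreier graph which is a tree apart from its loops. Let $Y$ be its vertex set. Since the action is transitive, $P_Y$ is finitely generated.

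Let $c\in\CC\Gamma$ be nonzero, and let $w$ be a longest word in its support. There are infinitely many $y\in Y$ from which $w$ traces a geodesic of length $|w|$. For such $y$, no other word $w'$ with $|w'|\leq|w|$ satisfies $w'\cdot y=w\cdot y$. Let $X\in\X_Y$ be a limit of the stabilizers of a sequence of distinct such points. Then the sum of $c$ over $wX$ is $c(w)\neq0$. So $\X_Y$ is faithful, and $A(P_Y)$ is simple.

On the other hand, every member of $\X_Y$ contains one of $g_1,g_2,g_3$, while the only locally finite subgroup of $\Gamma$ is trivial. So (F) fails, and $J\neq0$. Thus $\G(P_Y)$ is an ample groupoid with simple Steinberg algebra and non-simple reduced C*-algebra. Simplicity of its Steinberg algebra implies that it is minimal and effective \cite{CEPSS19}. This gives a negative answer to the question of \cite{CEPSS19} and to the two forms of it posed in \cite{Hu25}.
\end{ex}

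\begin{ex}\label{FDex}
{\bf Simplicity does not force amenability.}
This example uses the idea of Willett \cite{Wi15}. Let $\Gamma$ be free of rank two, let $N_k$ be the intersection of its subgroups of index at most $k$, and let $Y=\bigsqcup_k\Gamma/N_k$. The representation $\pi$ on $\ell^2(Y)$ contains every irreducible representation with finite image infinitely often. These representations separate the points of $C^*(\Gamma)$ \cite{LS04}. So $\pi$ is faithful on $C^*(\Gamma)$, and its image contains no nonzero compact operator.

Since $Y$ is infinite, a finite set of principal right ideals which meets every principal right ideal must include $P_Y$ itself. The boundary relations of \cite{BRRW14} are therefore vacuous. So $\Q(P_Y)$ is universal for a unitary representation $(v_g)$ and isometries $(v_y)$ with orthogonal ranges satisfying $v_gv_y=v_{g\cdot y}$. This is the Toeplitz-Pimsner algebra of $\ell^2(Y)\otimes C^*(\Gamma)$ with left action $\pi\otimes1$. Kumjian \cite{Ku04} showed that such an algebra is simple when $\pi$ is faithful and its image contains no nonzero compact operator. Thus $\Q(P_Y)$ is simple and condition 1 of Theorem \ref{main} holds, although $\G(P_Y)$ has a non-amenable isotropy group.
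\end{ex}

\end{document}
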